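\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Abel's Problem for Signature $(r,r,m)$]{Abel's Problem for
Fermat Equations of Signature $(r,r,m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\ge 5$ be a prime. We show that if $x^r+y^r=z^m$ in non-zero
coprime integers, and one of $x$, $y$, $z$ has at most $k$ distinct prime
factors, then $m\le (r-1)^4(k+1)^2/2$. Unlike the bounds given by linear
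forms in logarithms, this does not depend on the size of those prime
factors. The Fermat--Catalan conjecture for such solutions follows, for
every $r$ and $k$. As an example, we prove for all $m \ge 2$ that
$x^5+y^5=z^m$ has no solution in non-zero coprime integers with one of
$x$, $y$, $z$ a prime power.
\end{abstract}

\maketitle

\section{Introduction}
The generalized Fermat equation
\begin{equation}\label{eqn:main}
x^r+y^r=z^m, \qquad \gcd(x,y)=1, \qquad xyz\ne 0,
\end{equation}
with $r\ge 5$ prime and $m\ge 2$, is expected to have no integer solutions.
For $m\ge 3$ this is a case of Beal's conjecture. The Fermat--Catalan
conjecture predicts at least that there are only finitely many solutions
as $m$ varies. The principal known results are of three kinds.
\begin{enumerate}
\item[(i)] For fixed $r$ and $m$ there are finitely many solutions, by
Darmon and Granville \cite{DG}. There are none if $m=2$ or $3$
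\cite{DM}, \cite{Poonen}, if $m=r$ \cite{Wiles}, or if
$(r,m)=(5,7)$, $(5,19)$ or $(7,5)$ \cite{DS}.
\item[(ii)] Linear forms in logarithms bound $m$ in terms of $r$ and the
largest prime factor of $y$. This is due to Shorey, van der Poorten,
Tijdeman and Schinzel \cite{SPTS}; see \cite{BEG} for explicit bounds.
\item[(iii)] For various $r$ and large prime $m$, the modular method rules
out solutions satisfying a condition such as $2\mid z$ or $r\mid z$; see
\cite{DF}, \cite{Freitas}, \cite{Legendre} and the references there.
\end{enumerate}
The main obstacle to going further is the identity $1^r+0^r=1^m$. In
Darmon's programme \cite{Darmon} it produces a newform with complex
multiplication, whose elimination at present requires an unproved large
image conjecture \cite{CPV}.

In 1823 Abel claimed that none of the unknowns in Fermat's equation can
be a prime. The assertion, extended to prime powers, became known as
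Abel's conjecture, and it resisted the classical methods
\cite[Lecture IV]{Ribenboim}. The same question for \eqref{eqn:main} is
not answered by (i)--(iii). In particular (ii) gives no bound for $m$ if we
know only that $y$ is a prime.

\bigskip

Write $\omega(a)$ for the number of distinct primes dividing a non-zero
integer $a$. Our main theorem settles Abel's problem for
\eqref{eqn:main}, in a quantitative form, as soon as $m$ is large compared
with $r$.

\begin{thm}\label{thm:main}
Let $r\ge 5$ be a prime, and let $C$ be a non-zero integer with no prime
factor congruent to $1$ modulo $r$. Let $m\ge 2$, and let $x$, $y$, $z$ be
integers satisfying
\[
x^r+y^r=Cz^m, \qquad \gcd(x,y)=1, \qquad |xy|>1.
\]
Put $k=\min\{\omega(x),\omega(y),\omega(Cz)\}$. Then
\begin{equation}\label{eqn:bounds}
m\le \frac{(r-1)^4(k+1)^2}{2}
\qquad\text{and}\qquad
k+1\ge \frac{4}{(r-1)^3}\, m^{1-2/(r-1)}.
\end{equation}
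\end{thm}

Every solution of \eqref{eqn:main} has $|xy|>1$. Thus, if $m>2(r-1)^4$,
none of $|x|$, $|y|$, $|z|$ is a prime power. Applying
\cite[Theorem 2]{DG} to each of the exponents allowed by
\eqref{eqn:bounds} gives the following case of the Fermat--Catalan
conjecture.

\begin{cor}
Fix a prime $r\ge 5$ and an integer $k$. Then \eqref{eqn:main} has only
finitely many solutions $(x,y,z,m)$ with $m\ge 2$ in which one of $x$, $y$,
$z$ has at most $k$ distinct prime factors.
\end{cor}

The estimates behind Theorem~\ref{thm:main} are sharp enough to reach
small exponents. In Section~\ref{sec:example} we solve Abel's problem
completely for $r=5$: for every $m\ge 2$, each of $x$, $y$, $z$ in
\eqref{eqn:main} has at least two distinct prime factors. We do not solve
\eqref{eqn:main} itself, as the method cannot exclude solutions in which
$x$, $y$ and $z$ all have many prime factors.

\bigskip

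The proof of Theorem~\ref{thm:main} uses only the cyclotomic factor
\[
\Phi(x,y)=x^{r-1}-x^{r-2}y+\cdots+y^{r-1}
\]
of $x^r+y^r$. For $y=-1$ the equation in the next theorem is that of
Nagell and Ljunggren, for which Mih\u{a}ilescu \cite{MihNL} obtained a
bound of order $r^2$ on a prime exponent $m$.

\begin{thm}\label{thm:2}
Let $r\ge 5$ be a prime, and let $x$, $y$, $w$, $m$ be integers satisfying
\begin{equation}\label{eqn:NL}
\Phi(x,y)=r^e w^m, \qquad \gcd(x,y)=1, \quad e\in\{0,1\}, \quad
w>1, \quad m\ge 2.
\end{equation}
Then \eqref{eqn:bounds} holds with
$k=\min\{\omega(x),\omega(y),\omega(x+y)\}$. Moreover, if
$H=\max\{|x|,|y|\}$, then every prime power dividing $xy(x+y)$ is at most
\[
2^r m\,(2H)^{r^2/(2\sqrt{m})}.
\]
\end{thm}

Our argument builds on the \lq minus argument\rq\ for Catalan's equation,
due to Bugeaud and Hanrot \cite{BH} and Mih\u{a}ilescu \cite{MihCat}; see
also \cite[Chapter 11]{Schoof}. From these works we take the extraction of
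$m$-th roots in $\Q(\zeta_r)$ by Stickelberger's theorem, and the use of
the box principle to find a root close to $1$ at a complex place. We carry
out the same construction at each prime $q$ dividing $x$, $y$ or $x+y$. The
resulting inequality is independent of the size of $q$, because the box
principle is applied to a group of order $m$ rather than to the residue
field. The inequalities at the different places are then multiplied
together.

\section{Preliminaries}
The following notation is in force for the rest of the paper.

\medskip
\begin{tabular}{lll}
$r$, $n$ & $\quad$ & a prime $r\ge 5$, and $n=(r-1)/2$,\\
$K$ & & the field $\Q(\zeta)$, with $\zeta$ a primitive $r$-th root of unity,\\
$\fr$ & & the prime ideal $(1-\zeta)$ of $\OO_K$,\\
$G$ & & $\Gal(K/\Q)$, with elements $\sigma_a:\zeta\mapsto\zeta^a$,\\
$\iota$ & & complex conjugation $\sigma_{-1}$, also written
$\alpha\mapsto\overline{\alpha}$,\\
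$\mu_N$ & & the group of $N$-th roots of unity,\\
$|\cdot|_q$ & & the absolute value on $\overline{\Q}_q$ with $|q|_q=1/q$,\\
$(a)_q$ & & the largest power of the prime $q$ dividing the integer $a \ne 0$.
\end{tabular}

\bigskip

\begin{lem}\label{lem:factor}
Let $x$, $y$ be coprime integers. Then $r^2\nmid\Phi(x,y)$, and any prime
$\ell\ne r$ dividing $\Phi(x,y)$ satisfies $\ell\equiv 1\pmod{r}$ and
$\ell\nmid xy(x+y)$. If \eqref{eqn:NL} holds, then $w\ge 2r+1$, the integer
$xy(x+y)$ is non-zero and coprime to $w$, and
\[
(x+\zeta y)\OO_K=\fr^e\fa^m,
\]
where $\fa$ is an ideal of norm $w$ whose $r-1$ conjugates are pairwise
coprime.
\end{lem}
\begin{proof}
We have $\Phi(x,y)=\prod_{i=1}^{r-1}(x+\zeta^iy)$. For $0\le i<j\le r-1$,
an ideal dividing both $x+\zeta^iy$ and $x+\zeta^jy$ divides
$(1-\zeta)x$ and $(1-\zeta)y$, and so divides $\fr$. The factors with
$i\ge 1$ are conjugate. They therefore have the same valuation at $\fr$,
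which is at most $1$, and any other prime ideal dividing one of them has
trivial stabilizer in $G$. Also $\Phi(x,y)$ is plainly coprime to $xy$. All
the assertions follow.
\end{proof}

From now on we fix a solution of \eqref{eqn:NL}, with $\fa$ as in the lemma
and $H=\max\{|x|,|y|\}$. Since $\Phi(x,y)\le rH^{2n}$ and
$r^{1/(r-1)}\le 5^{1/4}<3/2$, we have
\begin{equation}\label{eqn:wH}
w^{m/(2n)}\le \tfrac32 H.
\end{equation}

We say that $\theta_1,\dots,\theta_n\in\Z[G]$ form an \textbf{admissible
system of weight $W$} if each $\theta_i$ is a sum of $W$ elements of $G$,
each $\fa^{\theta_i}$ is principal, and the elements $(1-\iota)\theta_i$
are linearly independent. The next lemma is classical; compare
\cite[Chapter 9]{Schoof}.

\begin{lem}\label{lem:stick}
There is an admissible system of weight $n$. If $\fa$ is principal, there
is one of weight $1$.
\end{lem}
\begin{proof}
If $\fa$ is principal, take $\theta_i=\sigma_i$. In general, let
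$\theta=\sum_{a=1}^{r-1}(a/r)\sigma_a^{-1}$ and put
\[
\theta_i=(1+\sigma_i-\sigma_{i+1})\theta
=\sum_{a=1}^{r-1}\left(\left\lfloor\frac{(i+1)a}{r}\right\rfloor
-\left\lfloor\frac{ia}{r}\right\rfloor\right)\sigma_a^{-1},
\qquad 1\le i\le n.
\]
Stickelberger's theorem \cite[Theorem 6.10]{Washington} says that
$\Z[G]\cap\theta\Z[G]$ annihilates the class group of $K$, so
$\fa^{\theta_i}$ is principal. The coefficients at $a$ and $r-a$ are $0$
and $1$ in some order, so the weight is $n$.

It remains to show that the $\theta_i$ span the $n$-dimensional algebra
$\Q[G]/(1+\iota)$ over $\Q$. The element $\theta$ is invertible in this
algebra, since $\chi(\theta)=B_{1,\overline{\chi}}\ne 0$ for each odd
character $\chi$. Modulo the $\Q$-span of the elements
$1+\sigma_i-\sigma_{i+1}$ we have $\sigma_i=i\sigma_1$ for
$1\le i\le n+1$. The relation $\sigma_{n+1}=-\sigma_n$ then gives
$r\sigma_1=0$, so the quotient is zero.
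\end{proof}

\begin{lem}\label{lem:root}
Let $\beta$ be an element of $\C$ or of $\overline{\Q}_q$ of absolute value
$1$, and let $\eta$ be a root of unity in the same field. Then there is a
root $\rho$ of $X^m-\eta$ such that, respectively,
\[
|\beta/\rho-1|\le\frac{\pi}{2m}\,|\beta^m-\eta|
\qquad\text{or}\qquad
|\beta/\rho-1|_q\le\frac{|\beta^m-\eta|_q}{|m|_q}.
\]
\end{lem}
\begin{proof}
In the complex case write $\beta^m/\eta=\exp(i\varphi)$ with
$|\varphi|\le\pi$, take $\rho=\beta\exp(-i\varphi/m)$, and use
\begin{equation}\label{eqn:arc}
\frac{2}{\pi}|\varphi|\le|\exp(i\varphi)-1|\le|\varphi|
\qquad (|\varphi|\le\pi).
\end{equation}
In the $q$-adic case let $\rho$ be a root nearest to $\beta$. Every other
root $\rho'$ satisfies $|\beta-\rho'|_q\ge|\rho-\rho'|_q$, and the product
of the $|\rho-\rho'|_q$ is $|m|_q$.
\end{proof}

Let $D$ be one of $x$, $y$, $x+y$. In these three cases respectively, put
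\[
\eta_D=\zeta^{-2},\quad 1,\quad -\zeta^{-1},
\qquad\qquad
\kappa_D=\zeta^{-2}-1,\quad \zeta-\zeta^{-1},\quad -1-\zeta^{-1}.
\]
We define $\gamma_D$ by the first formula below; the second follows by
direct calculation:
\begin{equation}\label{eqn:gamma}
\gamma_D=\eta_D\,\frac{x+\zeta y}{x+\zeta^{-1}y},
\qquad\qquad
\gamma_D-1=\frac{\kappa_D D}{x+\zeta^{-1}y}.
\end{equation}
Note that $\gamma_D\overline{\gamma}_D=1$ and that $\gamma_D$ generates the
fractional ideal $(\fa/\overline{\fa})^m$.

\begin{lem}\label{lem:close}
\begin{enumerate}
\item[(i)] If $q\mid D$ is prime, then under every embedding
$K\hookrightarrow\overline{\Q}_q$ we have $|\gamma_D-1|_q<1$ and
$|\gamma_D-1|_q\le|D/r|_q$.
\item[(ii)] Under every embedding $K\hookrightarrow\C$ we have
$|\gamma_D-1|\le r|D|/(2H)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $q\mid D$ then $q\nmid w$, so $|x+\zeta^{-1}y|_q=|1-\zeta|_q^e$. This
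gives (i). For (ii), write $\zeta=\exp(i\varphi)$. The imaginary parts of
$x+\zeta^{-1}y$ and $\zeta x+y$ show that
$|x+\zeta^{-1}y|\ge H|\sin\varphi|$. The ratio $|\kappa_D|/|\sin\varphi|$
equals $2$ or $1/|\sin(\varphi/2)|$, and both are at most $r/2$.
\end{proof}

\section{A bound in terms of a single place}
Let $L$ be a real number with the following property:
\begin{equation}\label{eqn:L}
\begin{gathered}
\text{every subgroup of $\Z^n$ of index at most $m$ contains}\\
\text{a non-zero vector $(c_i)$ with $|c_1|+\cdots+|c_n|\le L$.}
\end{gathered}
\end{equation}
For any integer $2\le j\le n$ we may take $L=(j!\,m)^{1/j}$. To see this,
intersect the subgroup with $\Z^j$, and apply Minkowski's theorem to the
region $\sum|c_i|\le L$ of $\R^j$, whose volume is $(2L)^j/j!$.

\begin{prop}\label{prop:place}
Suppose there is an admissible system of weight $W$, and let $L$ satisfy
\eqref{eqn:L}. Put $R=2^nw^{WL/2}$, and let $D$ be one of $x$, $y$, $x+y$.
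Then
\begin{enumerate}
\item[(i)] $(D)_q\le (rm)_q\,R$ for every prime $q\mid D$;
\item[(ii)] $H\le \dfrac{rWL}{2m}\,R\,|D|$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\gamma=\gamma_D$. Choose generators $\alpha_i$ of the ideals
$\fa^{\theta_i}$, and put $\beta_i=\alpha_i/\overline{\alpha}_i$. Then
$\beta_i^m/\gamma^{\theta_i}$ is a unit whose complex absolute values are
all $1$. By Kronecker's theorem it is a root of unity in $K$, so
\[
\beta_i^m=\eta_i\gamma^{\theta_i}, \qquad \eta_i\in\mu_{2r}.
\]

Fix an embedding $\tau$ of $K$ into $\overline{\Q}_q$ for (i), or into $\C$
for (ii), and identify $K$ with its image. Each $\beta_i$ has absolute
value $1$; in the first case this is because $q\nmid w$. Let
$\rho_i\in\mu_{2rm}$ be the $m$-th root of $\eta_i$ that
Lemma~\ref{lem:root} attaches to $\beta_i$. As $\gamma^{\theta_i}$ is a
product of $W$ conjugates of $\gamma$, Lemma~\ref{lem:close} gives
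\[
|\beta_i/\rho_i-1|_q\le\left|\frac{D}{rm}\right|_q
\qquad\text{or}\qquad
|\beta_i/\rho_i-1|\le\frac{\pi rW|D|}{4mH}.
\]
The group $\mu_{2rm}/\mu_{2r}$ has order $m$. By \eqref{eqn:L} there is a
non-zero vector $(c_i)\in\Z^n$ with $\sum|c_i|\le L$ and
$\prod\rho_i^{c_i}\in\mu_{2r}$. Consequently
\[
B=\prod_{i=1}^n(\beta_i/\rho_i)^{c_i}
\]
belongs to $K$. It satisfies $B\overline{B}=1$ and
\begin{equation}\label{eqn:B}
|B-1|_q\le\left|\frac{D}{rm}\right|_q
\qquad\text{or}\qquad
|B-1|\le\frac{\pi rWL|D|}{4mH}.
\end{equation}
Since $\overline{B}-1=-(B-1)/B$, the same estimate holds under the
embedding $\tau\circ\iota$.

The element $B$ generates $\fa^\Theta$, where
$\Theta=\sum c_i(1-\iota)\theta_i\ne 0$. The conjugates of $\fa$ are
pairwise coprime and $w>1$, so $B\ne 1$. Let
\[
A=\prod_{c_i>0}\overline{\alpha}_i^{\,c_i}\prod_{c_i<0}\alpha_i^{-c_i},
\qquad N=\Norm\bigl(A(B-1)\bigr).
\]
Both $A$ and $AB$ lie in $\OO_K$. Thus $N$ is a positive integer, and
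$\Norm(A)\le w^{WL}$.

For (i), we have $|B-1|\le 2$ under each of the $2n$ complex embeddings,
whence $N\le R^2$. Under every $q$-adic embedding $A(B-1)$ is integral, and
\eqref{eqn:B} applies to two of these embeddings. Hence
\[
R^{-2}\le N^{-1}\le|N|_q\le|D/(rm)|_q^2,
\]
which proves (i).

For (ii), we use \eqref{eqn:B} at $\tau$ and $\tau\circ\iota$, and
$|B-1|\le 2$ at the other complex embeddings. This gives
\[
1\le N^{1/2}\le \frac{R}{2}\cdot\frac{\pi rWL|D|}{4mH},
\]
and (ii) follows as $\pi<4$.
\end{proof}

\noindent\textbf{Remark.} The element $B$ varies with the place, but the
bound $R$ does not. The hypothesis $r\ge 5$ ensures that $n\ge 2$, so that
$L$ can be taken much smaller than $m$. By \eqref{eqn:wH}, $w^{WL/2}$ is
then a small power of $H$.

\begin{cor}\label{cor:product}
In the notation of Proposition~\ref{prop:place},
\[
H\le\tfrac12\,r^2WL\,R^{\omega(D)+1}.
\]
\end{cor}
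\begin{proof}
The product of the inequalities (i) gives $|D|\le rmR^{\omega(D)}$. Now
apply (ii).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
We first treat equation \eqref{eqn:NL}.

\begin{lem}\label{lem:count}
Suppose \eqref{eqn:NL} holds, and one of $x$, $y$, $x+y$ has at most $k$
distinct prime factors. Then
\[
m\le 2n^2(k+1)(j!\,m)^{1/j} \qquad\text{for } 2\le j\le n.
\]
In particular, \eqref{eqn:bounds} holds.
\end{lem}
\begin{proof}
Put $L=(j!\,m)^{1/j}$. As $L\ge 2$ and $n\ge 2$, the inequality is clear for
$m\le 10$. Suppose $m\ge 11$. Then $L\ge 4$, because $4^j/j!<11$ for all
$j$. By Lemma~\ref{lem:stick} we may apply Corollary~\ref{cor:product} with
$W=n$. Together with \eqref{eqn:wH} this gives
\[
w^{m/(2n)}\le\tfrac34\,r^2nL\,\bigl(2^nw^{nL/2}\bigr)^{k+1}.
\]
From $w\ge 2r+1\ge 11$ we obtain
\[
\tfrac34\,r^2n\le w^3/10, \qquad L/10\le w^{L-4}, \qquad 2^n\le w^{n/3}.
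\]
Comparing exponents of $w$, we find that
\[
\frac{m}{2n}\le L-1+(k+1)n\left(\frac{L}{2}+\frac13\right)\le (k+1)nL,
\]
where the last step uses $(k+1)n\ge 2$. This proves the inequality. The
case $j=2$ is the first bound in \eqref{eqn:bounds}. The case $j=n$ gives
the second, since $(n!)^{1/n}\le n$.
\end{proof}

Now let $x$, $y$, $z$ and $k$ be as in Theorem~\ref{thm:main}. By the first
part of Lemma~\ref{lem:factor}, a prime $\ell\ne r$ dividing $\Phi(x,y)$
divides neither $C$ nor $x+y$. Its exponent in $\Phi(x,y)$ is therefore a
multiple of $m$. Hence $\Phi(x,y)=r^ew^m$ with $e\in\{0,1\}$ and $w\ge 1$.
Since $H\ge 2$, we have
\[
\Phi(x,y)\ge H^{r-1}/2\ge 2^{r-2}>r,
\]
so $w>1$. Finally $x+y$ divides $Cz^m$, so $\omega(x+y)\le\omega(Cz)$. Thus
Lemma~\ref{lem:count} applies, and proves the theorem.

\section{Proof of Theorem~\ref{thm:2}}
The first assertion is contained in Lemma~\ref{lem:count}. The integers
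$x$, $y$, $x+y$ are pairwise coprime, so a prime power dividing their
product divides one of them. We apply Proposition~\ref{prop:place}(i) with
$W=n$ and $L=\sqrt{2m}$. By \eqref{eqn:wH}, the prime power is at most
\[
rm\,2^nw^{nL/2}\le r2^n m\,(2H)^{n^2\sqrt{2/m}}.
\]
It remains to note that $r2^n\le 2^r$ and $\sqrt{2}\,n^2\le r^2/2$.

\section{An Example: Fermat Equations of Signature $(5,5,m)$}
\label{sec:example}
For $r=5$, Theorem~\ref{thm:main} solves Abel's problem when $m>512$. We
now deal with all exponents.

\begin{thm}\label{thm:five}
Let $m\ge 2$, and let $x$, $y$, $z$ be non-zero coprime integers with
$x^5+y^5=z^m$. Then each of $x$, $y$, $z$ is divisible by at least two
distinct primes.
\end{thm}

Replacing $z$ by a power of itself, we may suppose that $m=p$ is prime.
There are no solutions for $p=2$, $3$ by Poonen \cite{Poonen}, for $p=5$ by
Dirichlet and Legendre, or for $p=7$ by Dahmen and Siksek \cite{DS}. We
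therefore assume that $p\ge 11$. As in the proof of
Theorem~\ref{thm:main}, equation \eqref{eqn:NL} holds, and
\begin{equation}\label{eqn:z}
z^p=(x+y)\,5^ew^p.
\end{equation}

The field $K=\Q(\zeta_5)$ has class number $1$. Thus $\fa=\alpha\OO_K$ for
some $\alpha$, and we may take $W=1$. The integer
$L=\lfloor\sqrt{2p}\rfloor$ satisfies \eqref{eqn:L}, and
\begin{equation}\label{eqn:Lp}
4\le L\le 2p/5, \qquad p\ge 2L+3.
\end{equation}
Indeed $L=4$, $5$ for $p=11$, $13$, while for $p\ge 17$ the upper bounds on
$L$ follow from $L\le\sqrt{2p}$. Let $D$ be one of $x$, $y$, $x+y$. From
\eqref{eqn:wH} and Proposition~\ref{prop:place} we have
\begin{equation}\label{eqn:three}
w^{p/4}\le\tfrac32H, \qquad H\le 4w^{L/2}|D|, \qquad
(D)_q\le 4w^{L/2} \quad\text{for } q\nmid 5p.
\end{equation}

By Kronecker's theorem, $\gamma_D/(\alpha/\overline{\alpha})^p$ lies in
$\mu_{10}$, and every element of this group is a $p$-th power. Hence
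\[
\gamma_D=\beta_D^p, \qquad \beta_D=\eta\alpha/\overline{\alpha}
\]
for some $\eta\in\mu_{10}$ depending on $D$. Put
$N_D=\Norm(\eta\alpha-\overline{\alpha})$. This is an integer, and
\begin{equation}\label{eqn:ND}
1\le N_D=w\Norm(\beta_D-1)\le 16w.
\end{equation}
We call a rational prime $q$ \textbf{special} if
$\Norm(\fq)\equiv 1\pmod{p}$ for the primes $\fq\mid q$ of $K$. A special
prime satisfies $q\nmid 5p$ and $p\mid q^4-1$.

\begin{lem}\label{lem:special}
Let $q$ be a prime dividing $D$.
\begin{enumerate}
\item[(i)] If $q$ is not special, then $(D)_q\le 2(5p)_q\,w^{1/4}$.
\item[(ii)] If $q$ is special and $\beta_D\equiv 1\pmod{\fq}$ for some
$\fq\mid q$, then $(D)_q\le 4w^{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider an embedding $K\hookrightarrow\overline{\Q}_q$ with
$|\beta_D-1|_q<1$. The binomial theorem gives
$|\beta_D^p-1|_q=|p|_q\,|\beta_D-1|_q$; for $q=p$ we use here that $p$ is
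odd and unramified in $K$. By Lemma~\ref{lem:close},
\[
|\beta_D-1|_q\le|D/(5p)|_q.
\]
In case (i) all four embeddings are of this kind, since
$\beta_D^p\equiv 1\pmod{\fq}$ and $(\OO_K/\fq)^*$ has no element of order
$p$. In case (ii) at least two of them are, since
$\overline{\beta}_D=1/\beta_D$. Both claims now follow from
$|N_D|_q\ge 1/(16w)$.
\end{proof}

\begin{lem}\label{lem:large}
We have $|x+y|>1$ and $w>\max\{p,24\}^4$.
\end{lem}
\begin{proof}
Take $D=x+y$. If $|D|=1$, then \eqref{eqn:three} gives
$w^{p/4}\le 6w^{L/2}$. By \eqref{eqn:Lp} this implies $w^3\le 6^4<11^3$,
contradicting $w\ge 11$.

We may therefore choose a prime $q\mid D$. By \eqref{eqn:z} we have
$q^p\mid D$ if $q\ne 5$, and $5^{p-1}\mid D$ if $q=5$. In all cases
$(D)_q/(5p)_q\ge 2^p$. If $q$ is not special, then
Lemma~\ref{lem:special} gives $w^{1/4}\ge 2^{p-1}$, which suffices.

Suppose $q$ is special. By \eqref{eqn:three} and $L\ge 4$,
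\[
w\ge(q^p/4)^{2/L}\ge\tfrac12\,q^{2p/L}.
\]
For $p=11$, $13$, the conditions $q\ne 5$ and $p\mid q^4-1$ force
$q\ge 23$, so $w\ge 23^5/2>24^4$. For $p\ge 17$ they force $q\ge 11$, so
$w\ge 11^{\sqrt{2p}}/2>\max\{p,24\}^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
The integers $|x+y|$ and $w$ are coprime and greater than $1$. Hence
$\omega(z)\ge 2$ by \eqref{eqn:z}. By symmetry it remains to exclude
$\omega(y)\le 1$. Suppose this holds, and take $D=y$ and $\beta=\beta_D$.
We claim that
\begin{equation}\label{eqn:claim}
H\le 16\,w^{(L+1)/2}.
\end{equation}

Assume first that $|y|>1$ is a power of a prime $q$ to which one of the two
parts of Lemma~\ref{lem:special} applies. Since $(5p)_q\le p<w^{1/4}$, both
parts give $|y|\le 4w^{1/2}$. The claim then follows from the second
inequality in \eqref{eqn:three}.

Otherwise, either $|y|=1$, or $|y|$ is a power of a special prime $q$ and
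$\beta\not\equiv 1\pmod{\fq}$ for all $\fq\mid q$. Then $|y|\le 4w^{L/2}$
by \eqref{eqn:three}, and
$\eta\alpha-\overline{\alpha}=\overline{\alpha}(\beta-1)$ is coprime to
$y$. This element divides
\[
(\eta\alpha)^p-\overline{\alpha}^{\,p}
=\overline{\alpha}^{\,p}(\gamma_D-1),
\]
which by \eqref{eqn:gamma} generates the ideal $y\,\fr^{1-e}$. It follows
that $N_D\le 5$. By \eqref{eqn:ND} and Lemma~\ref{lem:large}, there is a
complex embedding under which
\[
|\beta-1|\le(5/w)^{1/4}<2/p.
\]
By \eqref{eqn:arc} we can write $\beta=\exp(i\varphi)$ with
$|p\varphi|<\pi$. Using \eqref{eqn:arc} again, and then
Lemma~\ref{lem:close}, we obtain
\[
|\beta-1|\le|\varphi|\le\frac{\pi}{2p}\,|\gamma_D-1|
\le\frac{5\pi|y|}{4pH}\le\frac{|y|}{2H}.
\]
The same holds under the conjugate embedding, and $|\beta-1|\le 2$ under
the remaining two. Hence $1\le N_D\le wy^2/H^2$, and so
$H\le|y|w^{1/2}\le 4w^{(L+1)/2}$. This completes the proof of
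\eqref{eqn:claim}.

Finally, \eqref{eqn:three} and \eqref{eqn:claim} give
$w^{p/4}\le 24\,w^{(L+1)/2}$. As $p\ge 2L+3$, we deduce that $w\le 24^4$,
contradicting Lemma~\ref{lem:large}.
\end{proof}

\end{document}
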